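\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Non-radial conformal flow on S$^3$ and\\[3mm] weak field turbulence in AdS$_4$}
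\vskip 10mm
{\bf ABSTRACT}
\end{center}
\noindent
Small solutions of the conformally invariant cubic wave equation on $\R\times\Sp^3$ and in AdS$_4$ are governed by a resonant system whose radial part is the conformal flow. Its explicit solutions have periodic energy spectra, and it has been suggested that turbulence is absent. We prove that, once spherical symmetry is dropped, this system is weakly turbulent. For every $s>1$, with at most one exception, it has a global $H^s$ solution that obeys the reflecting AdS boundary condition and has unbounded $H^s$ norm. For all but countably many $s>1$, such solutions are generic in infinitely many invariant sectors. These sectors carry the maximally rotating flows, which share the explicit periodic dynamics of the conformal flow. The growth comes from rotating stationary states made of two unequal bubbles. A Lagrangian intersection argument inserts these states into a background solution, and requires no estimate on the linearized flow around that background.

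\section{Introduction}

A nonlinear wave confined to a bounded region may move energy to ever shorter scales, however small its amplitude. Interest in this possibility for anti-de Sitter (AdS) spacetime goes back to \cite{BR}. A basic model is the conformally invariant cubic wave equation on the three-sphere, whose restriction to a hemisphere describes a self-interacting scalar in AdS$_4$. All its linear frequencies are integers, so small solutions follow an autonomous resonant system. The conserved energy of this system controls the $H^1$ norm. A solution is called \emph{weakly turbulent} if some $H^s$ norm with $s>1$ is finite at all times but unbounded.

Bizo\'n, Craps, Evnin, Hunik, Luyten and Maliborski \cite{CF} derived the resonant system for radial fields and named it the conformal flow. They found a three-dimensional invariant manifold on which the transfer of energy is periodic and uniformly bounded. They asked whether there are weakly turbulent solutions, and judged this unlikely. Later work found more regular dynamics, including stable stationary states \cite{BHP1,BHP2}. Craps, Evnin and Luyten \cite{CEL} derived the resonant system without spherical symmetry. They also introduced a family of maximally rotating flows, labeled by a conformal dimension $\delta$, each with the same kind of invariant manifold and the same periodic returns. The common algebraic structure is described in \cite{BBE}.

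We show that the resonant system without spherical symmetry does have weakly turbulent solutions, and that they are generic for the maximally rotating flows with integer $\delta\ge4$. The radial sector is not covered by our argument, so the question of \cite{CF} remains open in its original radial form. For the wave equation itself we obtain a consequence about the weak field limit of a fixed profile, but not an unbounded orbit.

Unbounded orbits are known for several related equations. G\'erard and Grellier \cite{GG} proved that they are generic for the cubic Szeg\H{o} equation, using its integrability. Hani \cite{Hani} obtained them for the resonant cubic Schr\"odinger system on the two-torus, building on the finite growth in \cite{CKSTT}. Our use of Baire's theorem follows \cite{GG,Hani}. Chen \cite{Chen} has recently constructed them for the cubic Schr\"odinger equation on the square torus itself, using its integrable one-dimensional reduction as a background. Explicit cascades occur in specially designed resonant systems \cite{BE,BG,BCEI} and in coupled lowest Landau level equations \cite{ST}. On Schwarzschild--AdS backgrounds, Kehle and Moschidis \cite{KM} proved arbitrarily large inflation of Sobolev norms for a quasilinear cubic equation. We know of no published construction of an unbounded orbit for the systems of \cite{CF,CEL}.

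The main difficulty is to pass from large growth to infinite growth. One would like to add a small bubble of high frequency to a given solution and let the bubble grow. The smaller the bubble, the longer this takes. Meanwhile the background may amplify the disturbance exponentially, and we have no integrable structure to control it. We deal with this by requiring the true and the approximate evolution to agree only at the final time, and only for some pair of data in a Lagrangian family. Symplectic rigidity provides such a pair if the error in the \emph{Hamiltonian} is small along the approximate trajectories. Symplectic rigidity was brought to Hamiltonian PDEs by Kuksin \cite{Kuksin}, and Lagrangian rigidity has been used to find connecting orbits in finite dimensions by Entov and Polterovich \cite{EP}.

Section~2 sets up the model, states the results and collects the basic estimates. Section~3 proves the intersection lemma. Section~4 constructs the two-bubble stationary states, and section~5 combines the two ingredients. Section~6 lists what remains open. A spectral computation and the averaging argument are placed in the appendices.


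\section{Weak field dynamics on the Einstein cylinder and in AdS$_4$ without spherical symmetry}

Let $A=(1-\Delta_{\Sp^3})^{1/2}$, and let $\Pi_n$ be the projector onto spherical harmonics of degree $n$, on which $A=n+1$. The wave equation for a real field is
\begin{equation}\label{wave}
\phi_{tt}+A^2\phi+\phi^3=0 .
\end{equation}
Its resonant system \cite{CF,CEL}, for a complex function $U=\sum_n U_n$ with $U_n=\Pi_nU$, is
\begin{equation}\label{res}
i(n+1)\dot U_n=\sum_{j+k-l=n}\Pi_n\big(U_jU_k\bar U_l\big).
\end{equation}
This is an ordinary differential equation in $H^s(\Sp^3)$ for every $s\ge1$; see appendix~\ref{avg}. For $U_n=\alpha_n\sin((n+1)x)/\sin x$, with $x$ the polar angle, it is the conformal flow.

\begin{rem}
Write $\Sp^3=\{|z_1|^2+|z_2|^2=1\}\subset\C^2$. Solutions of \eqref{wave} that are odd under $z_2\mapsto\bar z_2$ correspond, by a conformal rescaling, to the conformally coupled scalar in AdS$_4$ with the reflecting (Dirichlet) boundary condition \cite{CF}. All solutions constructed below have this parity.
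\end{rem}

Fix an integer $\delta\ge2$ and put
\[
c_n^2=\binom{n+\delta-1}{n},\qquad C_n^2=\binom{n+2\delta-1}{n},\qquad
Z_n=\sqrt2\,c_n\,z_1^n\,\Im\big(z_2^{\delta-1}\big).
\]
The polynomial $Z_n$ is harmonic, and $AZ_n=(n+\delta)Z_n$. Let $H^s_\delta$ be the closed complex span of the $Z_n$ in $H^s(\Sp^3)$.

This sector is invariant under \eqref{res}. Indeed, let $n=a+b-j$. Under rotations of $z_1$ and $z_2$, the product $Z_aZ_b\bar Z_j$ has charges $m_1=n$ and $m_2\in\{\pm(\delta-1),\pm3(\delta-1)\}$. In \eqref{res} it is projected onto degree $n+\delta-1$, where $|m_1|+|m_2|\le n+\delta-1$. This forces $n\ge0$ and $|m_2|=\delta-1$. The harmonics with these charges are $z_1^nz_2^{\delta-1}$ and $z_1^n\bar z_2^{\delta-1}$, and parity selects the combination $Z_n$.

For the normalized measure on $\Sp^3$ one has $\int|z_1|^{2l}|z_2|^{2k}=l!\,k!/(l+k+1)!$. Hence
\[
(n+\delta)\int|Z_n|^2=1,\qquad
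\int Z_aZ_b\bar Z_j\bar Z_n=\frac{3}{2(2\delta-1)}\,\frac{c_ac_bc_jc_n}{C_{n+j}^2}\quad(a+b=n+j).
\]
After a constant rescaling of time, $U=\sum f_nZ_n$ therefore solves \eqref{res} exactly when
\begin{equation}\label{flow}
i\dot f_n=\sum_{j=0}^\infty\ \sum_{a+b=n+j}\frac{c_nc_jc_ac_b}{C_{n+j}^2}\,\bar f_jf_af_b .
\end{equation}
Up to normalization, this is the maximally rotating flow of \cite{CEL} with conformal dimension $\delta$. Our results are as follows.

\begin{thm}\label{generic}
There is a countable set $\Sigma\subset(1,\infty)$ with the following property. Let $s>1$, $s\notin\Sigma$, and let $\delta>6s-3$ be an integer. Then all solutions of \eqref{res} in $H^s_\delta$ are global, and the initial data for which
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\|U(t)\|_{H^s}=\infty
\end{equation}
form a dense countable intersection of open subsets of $H^s_\delta$.
\end{thm}

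\begin{thm}\label{exist}
For every $s>1$, with at most one exception, \eqref{res} has a solution $U\in C(\R,H^s)$ that is odd under $z_2\mapsto\bar z_2$ and satisfies \eqref{growth}. Its initial $H^s$ norm can be taken arbitrarily small.
\end{thm}

\begin{cor}\label{corwave}
Fix a solution $U$ as in Theorem~\ref{exist}, and let $\phi^\eps$ solve \eqref{wave} with $\phi^\eps+iA^{-1}\phi^\eps_t=2\eps U(0)$ at $t=0$. Then $\eps^{-1}\sup_{t\ge0}\|(\phi^\eps,\phi^\eps_t)\|_{H^s\times H^{s-1}}\to\infty$ as $\eps\to0$.
\end{cor}

We work with the generating function $f(z)=\sum f_ne_n(z)$, where $e_n=c_nz^n$, and with the inner products
\[
\langle f,g\rangle=\frac{\delta-1}{\pi}\int_{|z|<1}f\bar g\,(1-|z|^2)^{\delta-2},\qquad
[f,g]=\frac{2\delta-1}{\pi}\int_{|z|<1}f\bar g\,(1-|z|^2)^{2\delta-2}.
\]
The $e_n$ are orthonormal for the first, and the $C_nz^n$ for the second. Define
\[
\langle\cT(f,g,h),k\rangle=[fh,gk],\qquad \cN(f)=\cT(f,f,f),\qquad H(f)=\tfrac14[f^2,f^2].
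\]
Then \eqref{flow} reads $i\dot f=\cN(f)$. It is the Hamiltonian flow of $H$ for the symplectic form $\Re\langle i\,\cdot,\cdot\rangle$, and $dH(f)k=\Re\langle\cN(f),k\rangle$. Let $X^\gamma$ be the space with norm
\[
\|f\|_\gamma^2=\sum_{n\ge0}(n+1)^{2\gamma}|f_n|^2 .
\]
Thus $H^s_\delta$ corresponds to $X^\sigma$ with $\sigma=s-\frac12$.

\begin{lem}\label{tri}
If $\gamma_1,\gamma_2,\gamma_3<\delta/2$ and $\gamma=\gamma_1+\gamma_2+\gamma_3>-\delta/2$, then
\[
\|\cT(f,g,h)\|_\gamma\lesssim\|f\|_{\gamma_1}\|g\|_{\gamma_2}\|h\|_{\gamma_3}.
\]
\end{lem}

\begin{proof}
The coefficient of $C_lz^l$ in $fh$ is $(fh)_l=C_l^{-1}\sum_{a+b=l}c_ac_bf_ah_b$. We have $c_n^2\asymp(n+1)^{\delta-1}$ and $C_l^2\asymp(l+1)^{2\delta-1}$. Moreover,
\[
\sum_{a+b=l}(a+1)^{\delta-1-2\gamma_1}(b+1)^{\delta-1-2\gamma_3}\lesssim(l+1)^{2\delta-1-2\gamma_1-2\gamma_3},
\]
because both exponents on the left exceed $-1$. The Cauchy--Schwarz inequality gives
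\[
\sum_l(l+1)^{2\gamma_1+2\gamma_3}|(fh)_l|^2\lesssim\|f\|_{\gamma_1}^2\|h\|_{\gamma_3}^2 .
\]
Apply the same bound to $gk$ with the exponents $\gamma_2$ and $-\gamma$, whose sum is $-\gamma_1-\gamma_3$, and pair the two.
\end{proof}

The charge $\|f\|_0^2$ is conserved, and $\|\cN(f)\|_\gamma\lesssim\|f\|_0^2\|f\|_\gamma$ for $0\le\gamma<\delta/2$. So \eqref{flow} has a continuous global flow $\Phi_t$ on each such $X^\gamma$. Let $P_D$ project onto the modes $n<D$. The Galerkin system $i\dot f=P_D\cN(f)$ on the range of $P_D$ is Hamiltonian and obeys the same bounds. Its flow satisfies
\begin{equation}\label{gal}
\Phi^D_tP_Df\to\Phi_tf\ \text{ in }X^\gamma\text{ as }D\to\infty,\text{ uniformly on compact subsets of }\R\times X^\gamma .
\end{equation}
This follows from Gronwall's inequality, since $1-P_D\to0$ uniformly on compact sets.

The flow is invariant under the scaling $f(t)\mapsto af(a^2t)$, under phase shifts, and under the rotations $e^{i\theta L}$, where $Le_n=(n+\delta/2)e_n$. It is also invariant under the boosts (cf.\ \cite{BBE})
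\[
B_\tau f(z)=\frac{(1-p^2)^{\delta/2}}{(1-pz)^\delta}\,f\Big(\frac{z-p}{1-pz}\Big),\qquad p=\tanh\frac\tau2 .
\]
Indeed, $B_\tau$ is a unitary group for $\langle\cdot,\cdot\rangle$, and it acts on products by the analogous unitary group for $[\cdot,\cdot]$. Hence it commutes with $\cT$. Put $L_+=z^2\partial_z+\delta z$ and $L_-=\partial_z=L_+^*$, so that $L_+e_n=\sqrt{(n+1)(n+\delta)}\,e_{n+1}$. The generator of $B_\tau$ is $\cD=\frac12(L_+-L_-)$. With $J=\frac12(L_++L_-)$ we have $L\cD-\cD L=J$ and $J\cD-\cD J=L$, and therefore
\begin{equation}\label{conj}
B_{-\tau}LB_\tau=\cosh\tau\,L+\sinh\tau\,J .
\end{equation}

\begin{lem}\label{boost}
Let $\gamma\ge0$ and $\beta>\delta/2$. Then
\[
\|B_\tau f\|_\gamma\lesssim e^{\gamma|\tau|}\|f\|_\gamma,\qquad
\|B_\tau f\|_{-\gamma}\lesssim e^{-\min(\gamma,\delta/2)|\tau|}\|f\|_\beta ,
\]
where $\gamma\ne\delta/2$ in the second bound. In particular, $B_\tau\to0$ weakly on $X^0$ as $|\tau|\to\infty$.
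\end{lem}

\begin{proof}
The operator $J$ is tridiagonal with entries $O(n+1)$. So the first bound follows from \eqref{conj} for integer $\gamma$, and by interpolation in general.

For the second, put $N=e^{|\tau|}$. We have $\sup|f|\le\sum c_n|f_n|\lesssim\|f\|_\beta$, and hence $|B_\tau f(z)|\lesssim N^{-\delta/2}|1-pz|^{-\delta}\|f\|_\beta$. The integral of $|1-pz|^{-\delta}$ over the circle $|z|=1-\frac1{n+2}$ is $O((n+1)^{\delta-1})$. Cauchy's formula then gives
\[
|(B_\tau f)_n|\lesssim N^{-\delta/2}(n+1)^{(\delta-1)/2}\|f\|_\beta .
\]
Use this for $n\le N$, and unitarity for $n>N$.
\end{proof}


\section{An elementary shadowing lemma from Lagrangian intersections}

We use one result from symplectic topology. The Hofer length of a compactly supported Hamiltonian $G_t$, $0\le t\le T$, is $\int_0^T(\max G_t-\min G_t)\,dt$.

\medskip\noindent
{\bf Displacement bound} (Chekanov \cite{Che}). {\it Let $\cL$ be a closed Lagrangian submanifold of a geometrically bounded symplectic manifold, for example of $\C^d\times T^*Q$ with $Q$ closed. Suppose that the symplectic areas of all discs with boundary on $\cL$ are integer multiples of $\mathfrak a>0$. Then a Hamiltonian of Hofer length less than $\mathfrak a$ cannot map $\cL$ to a set disjoint from $\cL$.}

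\medskip\noindent
The earlier bound $\mathfrak a/2$ of Polterovich \cite{Pol} would also suffice.

A ball in $H^s$ becomes arbitrarily thin in the high modes, so a direct application of this bound yields nothing as the Galerkin cutoff is removed. The following lemma shows that thin directions cost nothing, provided that they hardly move.

Let $V=V_0\oplus\dots\oplus V_m$, where $V_j=\C^{d_j}$ with $d_j\ge2$ and the standard symplectic form. Write $f^{(j)}$ for the component of $f$ in $V_j$. Given $f_*\in V$ and radii $r_j>0$, put
\begin{equation}\label{lag}
\cL_j=\{r_je^{i\theta}v:\ \theta\in\R,\ v\in\R^{d_j},\ |v|=1\},\qquad \cL=f_*+\cL_0\times\dots\times\cL_m .
\end{equation}
The $\cL_j$ are classical examples of closed embedded Lagrangian submanifolds.

\begin{lem}\label{shadow}
Let $\Phi_t$ and $\Psi_t$, $0\le t\le T$, be Hamiltonian isotopies of $V$ starting at the identity, generated by smooth functions $H$ and $H+\Theta_t$. Assume that
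\begin{equation}\label{frozen}
|(\Phi_tf-f)^{(j)}|\le r_j/3,\qquad|(\Psi_tf-f)^{(j)}|\le r_j/3
\end{equation}
for all $f\in\cL$, $0\le t\le T$ and $j\ge1$. Assume also that
\begin{equation}\label{defect}
\int_0^T\max_{\Psi_t(\cL)}|\Theta_t|\,dt\le r_0^2/4 .
\end{equation}
Then $\Phi_T(\cL)\cap\Psi_T(\cL)\ne\emptyset$.
\end{lem}

\begin{proof}
Translate so that $f_*=0$. For $z\in\C^d$, write $z\cdot z=\sum z_k^2$. If $z\cdot z\ne0$, choose $\theta$, unique modulo $\pi$, with $e^{-2i\theta}z\cdot z>0$. Then $z=e^{i\theta}(\xi+i\eta)$ with real vectors satisfying $\xi\cdot\eta=0$ and $|\xi|>|\eta|$. Put $v=\xi/|\xi|$. The standard primitive of the symplectic form becomes
\begin{equation}\label{liou}
\tfrac12\Im(\bar z\cdot dz)=\tfrac12|z|^2d\theta-|\xi|\,\eta\cdot dv .
\end{equation}
Map $z\in V_j$ to the covector $\frac12(|z|^2-r_j^2)\,d\theta-|\xi|\,\eta\cdot dv$ at the point $r_je^{i\theta}v$ of $\cL_j$. This does not depend on the choice of $\theta$, and it is symplectic by \eqref{liou}. It is injective, because $|\xi|^2+|\eta|^2$ and $|\xi||\eta|$ determine $|\xi|>|\eta|$. So $\{z\cdot z\ne0\}$ embeds as an open subset of $T^*\cL_j$, and $\cL_j$ becomes the zero section. We may thus regard
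\[
\mathcal U=\{f\in V:\ f^{(j)}\cdot f^{(j)}\ne0\text{ for }1\le j\le m\}
\]
as an open subset of $\widehat V=V_0\times T^*(\cL_1\times\dots\times\cL_m)$. By Stokes' theorem and \eqref{liou}, every disc in $\widehat V$ with boundary on $\cL$ has area in $\frac{\pi}{2}r_0^2\,\mathbb Z$. The radii $r_1,\dots,r_m$ no longer appear.

Within distance $r_j/3$ of $\cL_j$ we have $|z\cdot z|\ge r_j^2(1-\frac23-\frac19)>0$. By \eqref{frozen}, the compact set swept out by $\Phi_t(\cL)$ and $\Psi_t(\cL)$ lies in $\mathcal U$. Choose $\chi\in C_c^\infty(\mathcal U)$ equal to $1$ near this set. Let $\widehat\Phi_t$ and $\widehat\Psi_t$ be the flows of $\chi H$ and $\chi(H+\Theta_t)$ on $\widehat V$. They agree with $\Phi_t$ and $\Psi_t$ on $\cL$.

The isotopy $\widehat\Phi_t^{-1}\widehat\Psi_t$ is generated by $(\chi\Theta_t)\circ\widehat\Phi_t$. On $\cL(t)=\widehat\Phi_t^{-1}\widehat\Psi_t(\cL)$, this function takes the values of $\Theta_t$ on $\Psi_t(\cL)$. Multiply it by a cutoff that equals $1$ near the trace $\bigcup_t\{t\}\times\cL(t)$ and is supported sufficiently close to it. (This device is standard; see \cite{Usher}.) The new Hamiltonian still carries $\cL$ to $\cL(T)$. By \eqref{defect}, its Hofer length exceeds $r_0^2/2$ by as little as we please, so it is less than $\pi r_0^2/4$. The displacement bound gives $\cL(T)\cap\cL\ne\emptyset$. Now apply $\widehat\Phi_T$.
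\end{proof}


\section{Stationary states}

A solution of
\begin{equation}\label{stat}
(1+\omega L)F=\cN(F)
\end{equation}
gives the stationary state $W(t)=e^{-it(1+\omega L)}F$, which transfers no energy between modes. A boost of $W$, however, rotates about an off-center point of the disc, and its spectrum oscillates. We construct states for which this oscillation is arbitrarily large.

\begin{prop}\label{engine}
Let $\delta\ge2$, $\frac12<\sigma<\frac\delta2$ and $\Gamma>0$. There exist a time $t_*>0$ and a solution $W$ of \eqref{flow}, bounded in $X^\beta$ for some $\beta>\delta/2$, such that for all sufficiently large $N$
\[
\|B_{\log N}W(0)\|_\sigma\le N^\sigma,\qquad \|B_{\log N}W(t_*)\|_\sigma\ge\Gamma N^\sigma .
\]
\end{prop}

The building blocks are the one-mode states
\[
h=\pm\sqrt{q_K}\,e_K,\qquad q_K=C_{2K}^2/c_K^4\asymp K+1,
\]
which solve $\cN(h)=h$. In solving \eqref{stat} we restrict to the subspace $X^0_\R$ of functions with real coefficients. On it, the derivative $\cN'(h)$ is symmetric, and it is compact by Lemma~\ref{tri}. Boost invariance gives $\cN'(h)\cD h=\cD h$. The next lemma is proved in appendix~\ref{nondeg}.

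\begin{lem}\label{kernel}
For $K=0$ and for infinitely many $K\ge1$, the kernel of $1-\cN'(h)$ in $X^0_\R$ is spanned by $\cD h$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{engine}]
We glue two bubbles by a Lyapunov--Schmidt reduction, in the manner of \cite{FW}. Fix a large $K$ as in Lemma~\ref{kernel}, and let $h_1=\sqrt{q_K}\,e_K$ and $h_2=(-1)^{K+1}e_0$. For large $R$ and for $x=(x_1,x_2)$ in a compact set, put
\begin{gather*}
F_1=B_{R+x_1}h_1,\qquad F_2=B_{-R-x_2}h_2,\qquad F^0=F_1+F_2,\qquad Y_i=\partial_{x_i}F_i,\\
d=2R+x_1+x_2,\qquad\mu=e^{-\delta R},\qquad\omega=\mu e^{-R},\qquad\cG=(1+\omega L)^{-1}.
\end{gather*}
In the first three steps, constants may depend on $K$, and limits are taken as $R\to\infty$, uniformly in $x$. To estimate an interaction between the bubbles, we first apply the boost that returns one of them to $h_1$ or $h_2$. Fix $\gamma\in(\delta/4,\delta/2)$.

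\smallskip\noindent
\emph{Step 1: the auxiliary equation.} Since $\cN$ is cubic,
\[
I:=\cN(F^0)-F^0=\cN'(F_1)F_2+\cN'(F_2)F_1 .
\]
Lemma~\ref{tri} with exponents $\gamma,\gamma,-2\gamma$ and Lemma~\ref{boost} give $\|I\|_0\lesssim e^{-\delta d/2}\lesssim\mu$. Also $\|\omega LF^0\|_0\lesssim\mu$. Hence
\begin{equation}\label{resid}
F^0-\cG\cN(F^0)=\cG(\omega LF^0-I)=O(\mu)\quad\text{in }X^0 .
\end{equation}
Let $\pi_i$ be the orthogonal projector onto $Y_i$, and let $\cK_i=\cN'(F_i)-\pi_i$. Each $\cK_i$ is a fixed compact symmetric operator conjugated by a boost. By Lemma~\ref{kernel}, $1-\cK_i$ is invertible. The following three limits hold in operator norm.
\begin{itemize}
\item $\cN'(F^0)-\cN'(F_1)-\cN'(F_2)\to0$, by Lemma~\ref{tri} with exponents $\gamma,-\gamma,0$.
\item $\cK_1\cK_2\to0$, by compactness and the weak convergence $B_{\pm d}\to0$.
\item $(1-\cG)\cN'(F_i)\to0$, by compactness. Indeed, $\|1-\cG\|\le1$, and for each polynomial $g$ we have $\|(1-\cG)B_{\pm(R+x_i)}g\|_0\le\omega\|LB_{\pm(R+x_i)}g\|_0\lesssim\mu$.
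\end{itemize}
Consequently,
\[
\cM:=1-\cG\cN'(F^0)+\pi_1+\pi_2=1-\cK_1-\cK_2+o(1)=(1-\cK_1)(1-\cK_2)+o(1)
\]
has a uniformly bounded inverse. Consider, for $F=F^0+\rho$, the equation
\begin{equation}\label{aux}
F-\cG\cN(F)+(\pi_1+\pi_2)\rho=0 .
\end{equation}
It has the form $\cM\rho=-\cG(\omega LF^0-I)+O(\|\rho\|_0^2)$. By \eqref{resid} and the contraction principle, it has a solution $\rho=O(\mu)$ in $X^0_\R$ that depends continuously on $x$.

\smallskip\noindent
\emph{Step 2: the positions.} We have $\cK_iY_i=0$, and $\cK_jY_i\to0$ for $j\ne i$. Thus $\cM^*Y_i=Y_i+o(1)$. Also $\cG Y_i=Y_i+o(1)$. Pairing \eqref{aux} with $Y_i$ gives
\[
-\langle\rho,Y_i\rangle=\langle\omega LF^0-I,Y_i\rangle+o(\mu).
\]
Put $E_i=\langle Lh_i,h_i\rangle$, so that $E_1=q_K(K+\delta/2)$ and $E_2=\delta/2$. From \eqref{conj} and $\langle Jh_i,h_i\rangle=0$ we get
\[
\langle LF_i,Y_i\rangle=\tfrac12\partial_{x_i}\langle LF_i,F_i\rangle=\tfrac12E_i\sinh(R+x_i).
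\]
For $j\ne i$, \eqref{conj} and weak convergence give $\langle LF_j,Y_i\rangle=o(e^R)$. Since $\cN'(F_i)$ is symmetric and fixes $Y_i$,
\[
\langle I,Y_i\rangle=\langle F_j,Y_i\rangle+\langle\cN'(F_j)F_i,Y_i\rangle=\partial_{x_i}\langle F_1,F_2\rangle+O(e^{-2\gamma d}).
\]
The last term was bounded by Lemma~\ref{tri} with exponents $\gamma,\gamma,-\gamma$, measuring $Y_i$ in $X^{-\gamma}$ after the boost. It is $o(\mu)$ because $\gamma>\delta/4$. The overlap is explicit:
\[
\langle F_1,F_2\rangle=(-1)^{K+1}(B_dh_1)(0)=-\sqrt{q_K}\,c_K\tanh^K(d/2)\cosh^{-\delta}(d/2).
\]
Altogether, $-\mu^{-1}\langle\rho,Y_i\rangle=\partial_{x_i}\mathcal V(x)+o(1)$, where
\[
\mathcal V(x)=\tfrac14E_1e^{x_1}+\tfrac14E_2e^{x_2}+2^\delta\sqrt{q_K}\,c_K\,e^{-\delta(x_1+x_2)/2}.
\]
This function is strictly convex and tends to infinity as $|x|\to\infty$. Its minimum point $x^*$ satisfies $E_1e^{x_1^*}=E_2e^{x_2^*}$, and its gradient points outward on the circle $|x-x^*|=1$. By Brouwer's theorem, for large $R$ there is an $x$ inside this circle with $\langle\rho,Y_1\rangle=\langle\rho,Y_2\rangle=0$. For this $x$, \eqref{aux} reduces to \eqref{stat}.

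\smallskip\noindent
\emph{Step 3: higher norms.} We have $F=\cG\cN(F)\in X^1$. By \eqref{stat},
\[
\omega\langle LF,F\rangle=\langle\cN(F)-F,F\rangle=O(\mu),
\]
so $\|F\|_{1/2}^2\lesssim e^R$. For $0\le\nu<\delta/2$, Lemma~\ref{tri} gives
\[
\|F\|_{\nu+1}\le\|\cN(F)\|_{\nu+1}\lesssim\|F\|_{1/2}^2\|F\|_\nu\lesssim e^R\|F\|_\nu .
\]
By iteration, $F\in X^\beta$ for all $\beta<\delta/2+1$. Take $\nu=\sigma$ and use the interpolation inequality $\|F\|_\sigma^{\sigma+1}\le\|F\|_0\|F\|_{\sigma+1}^\sigma$. This yields $\|F\|_{\sigma+1}\lesssim e^{(\sigma+1)R}$. The same bound holds for $F^0$, and hence for $\rho$. Since $\|\rho\|_0\to0$, interpolation gives $\|\rho\|_\sigma=o(e^{\sigma R})$.

\smallskip\noindent
\emph{Step 4: half a turn.} From now on, constants are independent of $K$, and $R$ is fixed and sufficiently large in terms of $K$. For $\tau\ge R+x_2$, Lemma~\ref{boost} gives
\begin{equation}\label{upper}
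\|B_\tau F\|_\sigma\lesssim e^{\sigma\tau}\big(e^{\sigma(R+x_1)}\|h_1\|_\sigma+e^{-\sigma(R+x_2)}+\|\rho\|_\sigma\big)\lesssim e^{\sigma(\tau+R+x_1)}K^{\sigma+1/2}.
\end{equation}
Let $W(t)=e^{-it(1+\omega L)}F$ and $t_*=\pi/\omega$. Up to a phase, $W(t_*)$ equals $F(-z)$. The map $z\mapsto-z$ conjugates $B_\tau$ to $B_{-\tau}$, so
\[
|\langle B_\tau W(t_*),B_{\tau+R+x_2}e_0\rangle|=|\langle F,F_2\rangle|\ge\tfrac12 .
\]
By duality and the second bound of Lemma~\ref{boost},
\begin{equation}\label{lower}
\|B_\tau W(t_*)\|_\sigma\gtrsim e^{\sigma(\tau+R+x_2)}.
\end{equation}
Now $e^{x_2-x_1}\asymp E_1/E_2\asymp K^2$. The ratio of the right-hand sides of \eqref{lower} and \eqref{upper} is therefore comparable to $K^{\sigma-1/2}$. Take $K$ large, and normalize $W$ by the scaling symmetry.
\end{proof}

\begin{rem}
The two bubbles carry comparable energies, but the second has about $K$ times less charge. Its frequency is thus about $K$ times higher. A strong boost amplifies whichever bubble points in its direction, and half a turn exchanges the two.
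\end{rem}


\section{Dynamics near a bounded orbit}

For $M\in\mathbb N$, the set
\begin{equation}\label{closed}
\{f\in X^\sigma:\ \|\Phi_tf\|_\sigma\le M\text{ for all }t\ge0\}
\end{equation}
is closed in $X^\sigma$. Let $\cO_\sigma$ be the union of the interiors of these sets. It consists of the data near which orbits are uniformly bounded. Both theorems follow from the next statement.

\begin{prop}\label{main}
If $\frac12<\sigma<\sigma'<\frac\delta6$, then no polynomial belongs to both $\cO_\sigma$ and $\cO_{\sigma'}$.
\end{prop}

\begin{proof}
Suppose that a polynomial $u$ belongs to both. Then there are $r,M>0$ such that for all $t\ge0$
\begin{equation}\label{hyp}
\|\Phi_t(u+g)\|_\sigma\le M\ \text{ if }\|g\|_\sigma\le2r,\qquad
\|\Phi_t(u+g)\|_{\sigma'}\le M\ \text{ if }\|g\|_{\sigma'}\le r .
\end{equation}
Take $W$ and $t_*$ from Proposition~\ref{engine} with $\Gamma=(2M+4)/r$. Constants below may depend on all these objects. They do not depend on the large parameters $N$ and $D$ that we now introduce.

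\smallskip\noindent
\emph{Step 1: scales.} Put
\[
a=rN^{-\sigma},\qquad b=N^{-\sigma'},\qquad T=t_*/a^2,\qquad \nu=3\sigma',\qquad\nu_+=3\sigma'+2\sigma .
\]
Define $\kappa$ by $\kappa^{2\sigma'+\sigma}=N^{\sigma'-\sigma}$. Then $\kappa\to\infty$ as $N\to\infty$, and
\begin{equation}\label{ab}
a=r\,b\,\kappa^{2\sigma'+\sigma}.
\end{equation}
We use the rescaled norms $|f|_\gamma=N^{-\gamma}\|f\|_\gamma$, in which Lemma~\ref{tri} holds unchanged. The bubble
\[
w(t)=a\,B_{\log N}W(a^2t)
\]
solves \eqref{flow}, with $\|w(0)\|_\sigma\le r$ and $\|w(T)\|_\sigma\ge2M+4$. Since $\nu<\delta/2$, Lemma~\ref{boost} gives $|w(t)|_\gamma\lesssim a$ for $|\gamma|\le\nu$.

Let $\Lambda=\lceil\kappa N\rceil$. Let $V_0$ be spanned by the modes $n<\Lambda$, and let $V_j$, $j\ge1$, be spanned by the modes $2^{j-1}\Lambda\le n<2^j\Lambda$. Put
\[
r_j=c\,\Lambda^{-\sigma'}2^{-j\nu_+}\asymp b\,\kappa^{-\sigma'}2^{-j\nu_+},\qquad
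\mathcal C=\{g:\ \|g^{(j)}\|_0\le r_j\text{ for all }j\ge0\}.
\]
We fix $c>0$, independent of $N$, so that $\|g\|_{\sigma'}\le r$ on $\mathcal C$. The set $\mathcal C$ is compact in $X^\nu$. On it, $|g|_\nu\lesssim\kappa^\nu r_0\lesssim b\kappa^{2\sigma'}\lesssim a$ by \eqref{ab}. Also $|u|_\nu\lesssim N^{-\nu}\lesssim a$.

\smallskip\noindent
\emph{Step 2: truncation.} For each $N$, choose $D=2^m\Lambda$ very large, so that in particular $u\in V=V_0\oplus\dots\oplus V_m$. For the rest of the proof, $\Phi_t$ denotes the Galerkin flow on $V$, $\cN$ stands for $P_D\cN$, and $w$ is the Galerkin solution with datum $P_Dw(0)$. By \eqref{hyp} and by \eqref{gal} in $X^\nu$, we can arrange that for $g\in\mathcal C\cap V$ and $0\le t\le T$
\begin{gather}
\|\Phi_t(u+g)\|_{\sigma'}\le M+1,\qquad\|\Phi_t(u+w(0)+g)\|_\sigma\le M+1,\label{h1}\\
|w(t)|_\gamma\lesssim a\quad(|\gamma|\le\nu),\qquad\|w(T)\|_\sigma\ge2M+3.\label{h2}
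\end{gather}
Let $\cL$ be the Lagrangian \eqref{lag} with center $f_*=u+w(0)$, so that $\cL\subset f_*+\mathcal C$.

\smallskip\noindent
\emph{Step 3: the approximate flow.} Let $S_t$ be the linearized flow along $w$:
\[
i\partial_tS_ty=\cN'(w(t))S_ty,\qquad S_0=1 .
\]
It is real linear and symplectic. Lemma~\ref{tri}, \eqref{h2} and Gronwall's inequality give $|S_ty|_{\sigma'}\lesssim|y|_{\sigma'}$ on $[0,T]$. Now let $-\nu\le\gamma\le\nu_+$. Apply Lemma~\ref{tri} again, measuring each factor $w$ with the exponent $(\gamma-\sigma')/2$, which lies in $[-\nu,\nu]$. Integration in time gives
\begin{equation}\label{dress}
|S_ty-y|_\gamma\lesssim a^2T|y|_{\sigma'}\lesssim|y|_{\sigma'}\qquad(-\nu\le\gamma\le\nu_+).
\end{equation}
Define
\[
\Psi_t(f)=w(t)+S_t\Phi_t(f-w(0)),
\]
so that $\Psi_0$ is the identity. Write $y=\Phi_t(f-w(0))$ and $v=S_ty$. The affine maps $y\mapsto w(t)+S_ty$ are generated by the second-order Taylor polynomial $H^{(2)}_t$ of $H$ at $w(t)$. By the composition rule for Hamiltonian isotopies, $\Psi_t$ is generated by the function whose value at $w+v$ is $H_t^{(2)}(w+v)+H(y)$. Since $H$ is quartic,
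\[
H(w+v)=H^{(2)}_t(w+v)+\Re\langle\cN(v),w\rangle+H(v).
\]
So $\Psi_t$ is generated by $H+\Theta_t$, where
\[
\Theta_t(w+v)=H(y)-H(v)-\Re\langle\cN(v),w\rangle .
\]
If $f\in\cL$, then \eqref{h1} gives $|y|_{\sigma'}\lesssim b$, and hence $|v|_{\sigma'}\lesssim b$. By Lemma~\ref{tri}, $|\cN(\cdot)|_\nu\lesssim b^3$ on the segment from $y$ to $v$. With \eqref{h2} and \eqref{dress} this yields
\[
|\Theta_t(w+v)|\lesssim b^3\big(|v-y|_{-\nu}+|w|_{-\nu}\big)\lesssim ab^3 .
\]
Therefore, by \eqref{ab},
\[
\int_0^T\max_{\Psi_t(\cL)}|\Theta_t|\,dt\lesssim b^3/a\lesssim\kappa^{-\sigma}r_0^2 .
\]
Thus \eqref{defect} holds for large $N$.

\smallskip\noindent
\emph{Step 4: the high modes hardly move.} Let $g\in\mathcal C\cap V$, and let $f(t)$ be any of the three solutions $w(t)$, $\Phi_t(u+g)$ and $\Phi_t(f_*+g)$. In each case, $|f(0)|_\nu\lesssim a$ and $|f(t)|_\sigma\lesssim a$ on $[0,T]$. Since $\sigma\le\nu-2\sigma\le\nu$, Lemma~\ref{tri} gives
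\[
|\dot f|_\nu\lesssim|f|_\sigma^2\,|f|_{\nu-2\sigma}\lesssim a^2\big(a+|f|_\nu\big).
\]
Hence $|f(t)|_\nu\lesssim a$ on $[0,T]$. Then $|\dot f|_{\nu_+}\lesssim|f|_\sigma^2|f|_\nu\lesssim a^3$, and so $|f(t)-f(0)|_{\nu_+}\lesssim a$.

For a point $f=f_*+g$ of $\cL$, and $y=\Phi_t(u+g)$, we have
\[
\Psi_tf-f=\big(w(t)-w(0)\big)+(S_ty-y)+(y-u-g).
\]
Using also \eqref{dress}, we see that both $\Phi_tf-f$ and $\Psi_tf-f$ are $O(a)$ in the norm $|\cdot|_{\nu_+}$. For $j\ge1$, their components in $V_j$ therefore have $X^0$ norm
\[
\lesssim a\,(2^j\kappa)^{-\nu_+}\lesssim\kappa^{-\sigma}r_j .
\]
Thus \eqref{frozen} holds for large $N$.

\smallskip\noindent
\emph{Step 5: conclusion.} By Lemma~\ref{shadow}, there are $g,g'\in\mathcal C\cap V$ with
\[
\Phi_T(f_*+g)=w(T)+S_Ty,\qquad y=\Phi_T(u+g').
\]
By \eqref{dress}, $\|S_Ty-y\|_\sigma\lesssim N^\sigma b=N^{\sigma-\sigma'}$. Then \eqref{h1} gives
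\[
\|w(T)\|_\sigma\le2M+2+O(N^{\sigma-\sigma'}),
\]
which contradicts \eqref{h2} for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
With $\sigma=s-\frac12$, the hypotheses say that $\frac12<\sigma<\frac\delta6$. Global existence was shown in section~2. Fix $\delta$. A nonempty $\cO_\sigma$ is open, so it contains a polynomial with coefficients in $\mathbb Q+i\mathbb Q$. By Proposition~\ref{main}, each such polynomial serves at most one $\sigma\in(\frac12,\frac\delta6)$. So $\cO_\sigma$ is nonempty for only countably many $\sigma$ in this interval. Let $\Sigma$ consist of the corresponding values of $s$, for all $\delta$.

If $\cO_\sigma$ is empty, all the closed sets \eqref{closed} are nowhere dense. By Baire's theorem, the intersection of their complements is dense. Solutions are continuous in time, so this intersection is exactly the set of data satisfying \eqref{growth}.
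\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Suppose that there is no such solution for two exponents $1<s<s'$. Choose an integer $\delta>6s'-3$, and put $\sigma=s-\frac12$ and $\sigma'=s'-\frac12$. The sets \eqref{closed} then cover $X^\sigma$, so by Baire's theorem $\cO_\sigma$ is dense in $X^\sigma$. Likewise, $\cO_{\sigma'}$ is dense in $X^{\sigma'}$. The set $\cO_\sigma\cap X^{\sigma'}$ is nonempty and open in $X^{\sigma'}$, so it meets $\cO_{\sigma'}$ in a nonempty open set. That set contains a polynomial, contrary to Proposition~\ref{main}. Finally, the scaling symmetry makes the initial norm as small as we please.
\end{proof}


\section{Summary and open questions}

The resonant system of the conformal cubic wave equation, on $\Sp^3$ and in AdS$_4$, has orbits that are unbounded in Sobolev norms above the energy. They are generic in sectors that also contain three-dimensional invariant manifolds with exactly periodic spectra, so such manifolds do not indicate the absence of turbulence. For the exponents in Theorem~\ref{exist}, no conservation law that is finite on $H^s$ can control the $H^s$ norm. As the Szeg\H{o} equation shows, this does not by itself exclude a Lax pair.

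The following questions are not settled here.
\begin{itemize}
\item Does the radial conformal flow have unbounded orbits for $s>1$? Our proof uses the rapid decay of interactions between distant frequencies in Lemma~\ref{tri}. This decay reflects the vanishing of the field on the circle $z_2=0$, where the high modes concentrate. Radial waves interact more strongly.
\item Does the wave equation \eqref{wave} itself have unbounded orbits? The sectors $H^s_\delta$ are invariant only after averaging.
\item Can the exceptional exponents be removed? They arise because Proposition~\ref{main} compares two norms, and we have no reason to think that any exist.
\item How fast can the norms grow, and can the data be smooth? The argument gives no rate.
\end{itemize}


\appendix

\section{Linearization at the one-mode states}\label{nondeg}

We prove Lemma~\ref{kernel}. On $X^0_\R$ we have $\cN'(h)v=2\cT(h,h,v)+\cT(h,v,h)$, that is,
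\[
\cN'(h)e_n=\frac{2c_n^2C_{2K}^2}{c_K^2C_{K+n}^2}\,e_n+\frac{c_nc_{2K-n}}{c_K^2}\,e_{2K-n},
\]
where the last term is absent for $n>2K$. The eigenvalue on $e_K$ is $3$. For $K=0$, the other eigenvalues are $2c_n^2/C_n^2$ with $n\ge1$. They decrease strictly and equal $1$ at $n=1$, which settles this case.

Now let $K\ge1$. Introduce the polynomials
\begin{gather*}
p(t,\eta)=\prod_{k=1}^{\delta-1}(1+t+k\eta),\qquad P(t,\eta)=\prod_{k=1}^{2\delta-1}(2+t+k\eta),\\
\mathsf m(t,\eta)=p(t,\eta)P(t,\eta),\qquad \mathsf n(t,\eta)=2P(0,\eta)p(t,\eta)-p(0,\eta)P(t,\eta),\\
\Delta(t,\eta)=\mathsf m(t,\eta)\,\mathsf m(-t,\eta)-\mathsf n(t,\eta)\,\mathsf n(-t,\eta).
\end{gather*}
Put $t=j/K$ and $\eta=1/K$. For $j\ne0$, the diagonal entry of $\cN'(h)-1$ at $e_{K+j}$ is $(c_{K+j}^2/c_K^2)\,\mathsf n/\mathsf m$. So for $j>K$, the vector $e_{K+j}$ lies in the kernel exactly when $\mathsf n(t,\eta)=0$. For $1\le j\le K$, the block spanned by $e_{K\pm j}$ is singular exactly when $\Delta(t,\eta)=0$. The block $j=1$ contains $\cD h$. Its off-diagonal entry is nonzero, so its kernel is one-dimensional. We must exclude all $j\ge2$.

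The polynomial $\Delta$ is even in $t$ and vanishes at $t=0$. It also vanishes at $t=\eta=1/K$ for every $K$. Hence
\[
\Delta=t^2(t^2-\eta^2)\,\Xi(t,\eta)
\]
for some polynomial $\Xi$. If the lemma fails for $K$, then for some integer $j$ the number $j/K$ is either a root of $\Xi(\cdot,1/K)$ in $[0,1]$ or a root of $\mathsf n(\cdot,1/K)$ in $[1,\infty)$.

We claim that, at $\eta=0$, all roots in these intervals are irrational. The polynomials
\[
\mathsf n(t,0)=2^{2\delta}(1+t)^{\delta-1}-(2+t)^{2\delta-1}
\]
and $\Delta(t,0)$ have integer coefficients and leading coefficient $\pm1$. Their rational roots are therefore integers. An integer $t\ge1$ is not a root of $\mathsf n(t,0)$, because $1+t\ge2$ is coprime to $2+t$ and $\delta\ge2$. Next, $\mathsf m(-1,0)=0$ and $\mathsf n(-1,0)=-1$, so $\Delta(1,0)=\mathsf n(1,0)\ne0$. Finally,
\begin{align*}
g(t):=\frac{\mathsf n(t,0)}{\mathsf m(t,0)}&=2\Big(1+\frac t2\Big)^{1-2\delta}-(1+t)^{1-\delta}\\
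&=1-\delta t+\frac{\delta^2}2t^2-\frac{2\delta^3+\delta}{12}t^3+\frac{2\delta^4+\delta^2+3\delta}{48}t^4+O(t^5).
\end{align*}
This gives $1-g(t)g(-t)=\frac18\delta(\delta-1)t^4+O(t^6)$, so $\Xi(0,0)\ne0$. The claim follows.

The leading coefficients in $t$ of $\Xi$ and $\mathsf n$ do not vanish at $\eta=0$. For small $\eta>0$, their roots are thus given by finitely many convergent Puiseux series $t_1(\eta),\dots,t_k(\eta)$ with finite limits at $0$. By the claim, only branches with an irrational real limit can cause a failure for large $K$. For such a branch and a fixed integer $l\ge1$,
\[
(K+l)\,t_i\Big(\frac1{K+l}\Big)-K\,t_i\Big(\frac1K\Big)\longrightarrow l\,t_i(0)\notin\mathbb Z\qquad(K\to\infty).
\]
So for large $K$ the two terms on the left cannot both be integers. Among any $k+1$ consecutive large values of $K$, each branch therefore causes at most one failure. The lemma holds for at least one of these values. \qed

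\section{Time averaging}\label{avg}

We recall the standard averaging argument and deduce Corollary~\ref{corwave}. For $s\ge1$, the map $(u,v,w)\mapsto A^{-1}(uvw)$ is bounded on $H^s(\Sp^3)$, by the fractional Leibniz rule and the embedding $H^1\subset L^6$. The function $\mathsf V=(2\eps)^{-1}e^{itA}(\phi+iA^{-1}\phi_t)$ satisfies
\[
i\dot{\mathsf V}=\eps^2\mathcal F(t,\mathsf V),\qquad\mathcal F(t,\mathsf V)=\tfrac12e^{itA}A^{-1}\big(2\Re e^{-itA}\mathsf V\big)^3 .
\]
Here $\mathcal F$ is a bounded cubic map on $H^s$, strongly continuous and $2\pi$-periodic in $t$. In its time average $\mathcal F_0$, resonances of the form $n_1=n_2+n_3+n_4+2$ drop out, since a harmonic of degree $n_1$ is orthogonal to all polynomials of lower degree \cite{CF,CEL}. Hence $A\mathcal F_0$ is $\frac32$ times the right-hand side of \eqref{res}.

Let $U$ be a global $H^s$ solution of \eqref{res}, and put $\mathsf V_0(t)=U(\frac32\eps^2t)$. Fix $\tau>0$. For $0\le\eps^2t\le\tau$, the function
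\[
\mathsf V_0(t)-i\eps^2\int_0^t\big(\mathcal F(t',\mathsf V_0(t))-\mathcal F_0(\mathsf V_0(t))\big)\,dt'
\]
differs from $\mathsf V_0$ by $O(\eps^2)$ and solves the equation for $\mathsf V$ with an error $O(\eps^4)$. If $\mathsf V(0)=U(0)$, Gronwall's inequality gives $\|\mathsf V-\mathsf V_0\|_{H^s}=O(\eps^2)$ on this interval. Since $\tau$ is arbitrary,
\[
\liminf_{\eps\to0}\,\sup_{t\ge0}\|\mathsf V(t)\|_{H^s}\ge\sup_{t\ge0}\|U(t)\|_{H^s},
\]
and Corollary~\ref{corwave} follows. \qed


\begin{thebibliography}{99}

\bibitem{BR} P.~Bizo\'n and A.~Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys.\ Rev.\ Lett.\ {\bf 107} (2011) 031102.

\bibitem{CF} P.~Bizo\'n, B.~Craps, O.~Evnin, D.~Hunik, V.~Luyten and M.~Maliborski, \emph{Conformal flow on $S^3$ and weak field integrability in AdS$_4$}, Commun.\ Math.\ Phys.\ {\bf 353} (2017) 1179, arXiv:1608.07227.

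\bibitem{BHP1} P.~Bizo\'n, D.~Hunik-Kostyra and D.~Pelinovsky, \emph{Ground state of the conformal flow on $\Sp^3$}, arXiv:1706.07726.

\bibitem{BHP2} P.~Bizo\'n, D.~Hunik-Kostyra and D.~Pelinovsky, \emph{Stationary states of the cubic conformal flow on $\Sp^3$}, arXiv:1807.00426.

\bibitem{CEL} B.~Craps, O.~Evnin and V.~Luyten, \emph{Maximally rotating waves in AdS and on spheres}, arXiv:1707.08501.

\bibitem{BBE} A.~Biasi, P.~Bizo\'n and O.~Evnin, \emph{Solvable cubic resonant systems}, arXiv:1805.03634.

\bibitem{GG} P.~G\'erard and S.~Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque {\bf 389} (2017).

\bibitem{Hani} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch.\ Ration.\ Mech.\ Anal.\ {\bf 211} (2014) 929.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent.\ Math.\ {\bf 181} (2010) 39.

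\bibitem{Chen} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{BE} A.~Biasi and O.~Evnin, \emph{Turbulent cascades in a truncation of the cubic Szeg\H{o} equation and related systems}, arXiv:2002.07785.

\bibitem{BG} A.~Biasi and P.~G\'erard, \emph{Energy cascades and condensation via coherent dynamics in Hamiltonian systems}, arXiv:2412.03663.

\bibitem{BCEI} A.~Biasi, B.~Cownden, O.~Evnin and A.~Iturbe Jabaloyes, \emph{Coherent energy cascades in nonlinear disordered Hamiltonians}, arXiv:2609.36009.

\bibitem{ST} V.~Schwinte and L.~Thomann, \emph{Growth of Sobolev norms for coupled Lowest Landau Level equations}, arXiv:2006.01468.

\bibitem{KM} C.~Kehle and G.~Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes}, arXiv:2604.12118.

\bibitem{Kuksin} S.~B.~Kuksin, \emph{Infinite-dimensional symplectic capacities and a squeezing theorem for Hamiltonian PDE's}, Commun.\ Math.\ Phys.\ {\bf 167} (1995) 531.

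\bibitem{EP} M.~Entov and L.~Polterovich, \emph{Lagrangian tetragons and instabilities in Hamiltonian dynamics}, arXiv:1510.01748.

\bibitem{Che} Yu.~V.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math.\ J.\ {\bf 95} (1998) 213.

\bibitem{Pol} L.~Polterovich, \emph{Symplectic displacement energy for Lagrangian submanifolds}, Ergodic Theory Dynam.\ Systems {\bf 13} (1993) 357.

\bibitem{Usher} M.~Usher, \emph{Observations on the Hofer distance between closed subsets}, arXiv:1409.2577.

\bibitem{FW} A.~Floer and A.~Weinstein, \emph{Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential}, J.\ Funct.\ Anal.\ {\bf 69} (1986) 397.

\end{thebibliography}

\end{document}
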